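\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,mathrsfs,mathtools}
\usepackage[shortlabels]{enumitem}
\usepackage[margin=1.2in]{geometry}
\usepackage[hidelinks]{hyperref}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\E}{\mathbb E}
\newcommand{\dd}{\mathrm d}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\sP}{\mathscr P}
\newcommand{\sV}{\mathscr V}
\newcommand{\fS}{\mathfrak S}
\newcommand{\gap}{\mathrm{gap}}
\newcommand{\IP}{\mathrm{IP}}
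\newcommand{\RW}{\mathrm{RW}}
\newcommand{\KMP}{\mathrm{KMP}}
\newcommand{\BEP}{\mathrm{BEP}}
\newcommand{\SIP}{\mathrm{SIP}}
\newcommand{\Un}{\mathrm U}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Dir}{\mathrm{Dir}}
\newcommand{\Beta}{\mathrm{Beta}}
\newcommand{\sh}{\mathrm{sh}}
\DeclareMathOperator{\ran}{ran}
\DeclareMathOperator{\spec}{spec}
\DeclareMathOperator{\sgn}{sgn}
\newcommand{\scal}[2]{\langle #1,#2\rangle}

\title[Aldous' phenomena for diffusions and on the unitary group]{Aldous' spectral gap phenomena\\ for energy diffusions and on the unitary group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Caputo, Quattropani and Sau proved that the spectral gap of the Kipnis--Marchioro--Presutti (KMP) model on a weighted hypergraph is attained by a polynomial of degree at most two. We extend their theorem in two directions that they left open.

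First, the degree-two reduction holds for every dynamics on the simplex which damps the Dirichlet orthogonal polynomials of each block at a rate that is a nondecreasing function of their degree. This class contains the Brownian energy process. As a consequence, the two-particle spectral gap identity for the symmetric inclusion process, conjectured by Kim and Sau, holds for all graphs and all site weights.

Second, the spectral gap of the random walk on $\Un(n)$ or $\SO(n)$ generated by a weighted hypergraph is the minimum of the two-particle KMP gap and the gap of the interchange process. This proves the conjecture of Alon and Puder on the unitary group for every weighted graph. For general hypergraphs, it reduces their conjecture to Caputo's conjecture on the symmetric group, which remains open.

Both results follow from one comparison principle, which turns a slow mode of the dynamics into a quadratic polynomial that is at least as slow.
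\end{abstract}

\maketitle
\tableofcontents

\section{Introduction, models and main results}\label{sec:intro}

Several conservative Markov processes relax at a rate that can be read off from a system of very few particles, whatever the underlying geometry. The prototype is the interchange process on a weighted graph, whose spectral gap equals that of a single random walk. This was conjectured by Aldous and proved by Caputo, Liggett and Richthammer \cite{CLR}. Caputo's conjecture that the same holds on weighted hypergraphs is open; see \cite{BC,AKP} for known cases.

For models with continuous energies one particle is not always enough, and the expected statement is that two are. Caputo, Quattropani and Sau \cite{CQS} recently proved this for the Kipnis--Marchioro--Presutti (KMP) model \cite{KMP} on an arbitrary hypergraph, and more generally whenever the energies are updated by random stochastic matrices. Their proof rests on the positivity of a dual Markov semigroup, the hidden model.

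In \cite[Section 1.4.6]{CQS} they point to two degree-two reductions that their work leaves open. The first concerns the Brownian energy process and its particle counterpart, the symmetric inclusion process. Here the two-particle identity was conjectured by Kim and Sau \cite[Section 1.3]{KS2}, who proved it when all site weights are at least one \cite{KS1}, and asymptotically as the site weights vanish \cite{KS2}. The second is a conjecture of Alon and Puder \cite[Conjectures 1.7 and 1.14]{AP} on random walks on the unitary group, of which the KMP model describes a single column. It was known when the weight of a block depends only on its size, and when every block misses at most one site \cite[Theorems 1.4 and 1.5]{AP}.

We prove the first conjecture in full, as a special case of an extension of \cite[Theorem 1.1]{CQS}. We prove the second for all weighted graphs. For general hypergraphs we show that it is equivalent to an inequality on the symmetric group which is implied by Caputo's conjecture. We do not prove that inequality.

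\subsection{Dynamics on the simplex: Aldous' spectral gap phenomenon}\label{sec:intro-simplex}

Let $n\ge2$ and $[n]=\{1,\dots,n\}$. A \emph{block} is a set of at least two sites, and all sums over $B$ run over blocks. Given positive site weights $\alpha=(\alpha_x)_{x\in[n]}$, let $\mu=\Dir(\alpha)$ be the Dirichlet distribution on
\[
\Omega=\Big\{\eta\in[0,1]^n:\ \sum_{x\in[n]}\eta_x=1\Big\}.
\]
We write $\sP_k\subseteq L^2(\mu)$ for the polynomials on $\Omega$ of degree at most $k$, and $\ominus$ for orthogonal complements.

\subsubsection{Setting and first main result}
For a block $B$, let $\eta(B)=\sum_{x\in B}\eta_x$. Under $\mu$, the vector of proportions
\[
U^B=\big(\eta_x/\eta(B)\big)_{x\in B}
\]
has law $\Dir((\alpha_x)_{x\in B})$ and is independent of $\eta^{B^c}=(\eta_x)_{x\notin B}$. Let $\Pi^B_{\le\ell}$ be the orthogonal projection of $L^2(\mu)$ onto the polynomials of degree at most $\ell$ in $U^B$ whose coefficients are square-integrable functions of $\eta^{B^c}$. Thus $\Pi^B_{\le0}$ is the conditional expectation $\mu_B=\mu(\,\cdot\mid\eta^{B^c})$. For $\ell\ge1$, set $\Pi_\ell^B=\Pi^B_{\le\ell}-\Pi^B_{\le\ell-1}$.

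Given finite rates $h_B(\ell)\ge0$, we consider the operator
\begin{equation}\label{eq:gen}
\cL=-\sum_B\sum_{\ell\ge1}h_B(\ell)\,\Pi^B_\ell .
\end{equation}
Each $\Pi_\ell^B$ preserves $\sP_k$ and vanishes on it when $\ell>k$; see Section \ref{sec:layers}. Hence $\cL$ is well defined and symmetric on polynomials, and it has an orthonormal basis of polynomial eigenfunctions. Let $\gap(\cL|_{\sP_k})$ be the smallest eigenvalue of $-\cL$ on $\sP_k\ominus\sP_0$. This is nonincreasing in $k$, and the spectral gap of the closure of $\cL$ is
\[
\gap(\cL)=\inf_{k\ge1}\gap(\cL|_{\sP_k}).
\]

\begin{theorem}[Dynamics on the simplex]\label{th:simplex}
Let $\alpha$ be any positive site weights, and assume that
\begin{equation}\label{eq:H}
0\le h_B(1)\le h_B(2)\le h_B(\ell)\qquad\text{for every block $B$ and every $\ell\ge3$}.
\end{equation}
Then
\[
\gap(\cL)=\gap(\cL|_{\sP_2}).
\]
\end{theorem}

When $h_B(\ell)=w_B$ does not depend on $\ell$, the operator $\cL=\sum_Bw_B(\mu_B-I)$ generates the $(\alpha,w)$-KMP model, and Theorem \ref{th:simplex} is \cite[Theorem 1.1]{CQS}. Some ordering of the rates is needed: if $[n]$ is the only active block, then $\gap(\cL)=\inf_\ell h_{[n]}(\ell)$.

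\subsubsection{The Brownian energy and inclusion processes}
Fix conductances $c_{xy}=c_{yx}\ge0$ and write $\partial_x=\partial/\partial\eta_x$. The Brownian energy process \cite{GKRV} is the diffusion on $\Omega$ with generator
\begin{equation}\label{eq:BEP}
\cL^{\BEP}=\sum_{x<y}c_{xy}\Big\{\eta_x\eta_y(\partial_x-\partial_y)^2-(\alpha_y\eta_x-\alpha_x\eta_y)(\partial_x-\partial_y)\Big\}.
\end{equation}
The symmetric inclusion process with $k$ particles lives on the occupation vectors $\xi\in\{0,1,\dots\}^n$ with $\sum_x\xi_x=k$, and has generator
\begin{equation}\label{eq:SIP}
L_k^{\SIP}\psi(\xi)=\sum_{x\ne y}c_{xy}\,\xi_x(\alpha_y+\xi_y)\big(\psi(\xi-\delta_x+\delta_y)-\psi(\xi)\big).
\end{equation}
The operator \eqref{eq:BEP} has the form \eqref{eq:gen} with $h_{\{x,y\}}(\ell)=c_{xy}\,\ell(\ell+\alpha_x+\alpha_y-1)$. We obtain the identity conjectured in \cite{KS2}.

\begin{corollary}[BEP and SIP]\label{cor:SIP}
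For all nonnegative conductances and all positive site weights,
\[
\gap(\cL^{\BEP})=\gap(\cL^{\BEP}|_{\sP_2})=\gap(L_2^{\SIP})=\gap(L_k^{\SIP}),\qquad k\ge2 .
\]
\end{corollary}

Two cannot be replaced by one here \cite{KS2}. Since \eqref{eq:H} is preserved under sums, Theorem \ref{th:simplex} also covers any superposition of this diffusion with KMP updates on a hypergraph.

\subsection{Random walks on the unitary and orthogonal groups}\label{sec:intro-groups}

We treat two cases together:
\begin{equation}\label{eq:cases}
G=\Un(n),\quad a=1,\qquad\text{or}\qquad G=\SO(n),\quad a=\tfrac12 .
\end{equation}

\subsubsection{Setting and second main result}
For a block $B$, let $G_B\le G$ be the copy of $\Un(|B|)$ or $\SO(|B|)$ acting on the coordinates in $B$. Given block weights $w_B\ge0$, consider the random walk on $G$ with generator
\begin{equation}\label{eq:gen-G}
\cG F(g)=\sum_Bw_B\int_{G_B}\big(F(ug)-F(g)\big)\,\dd u,
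\end{equation}
where $\dd u$ is the Haar probability measure. Let $\gap_G(w)$ be its spectral gap in $L^2(G)$. For $G=\Un(n)$ this is the walk of \cite{AP}. For $G=\SO(n)$ and blocks of size two, it is Kac's walk on rotation matrices over a weighted graph.

We compare $\gap_G(w)$ with the gaps of three finite Markov chains.
\begin{itemize}
\item $\gap_{\IP}(w)$ is the gap of the interchange process on $\fS_n$. Here the labels at the sites of $B$ are permuted uniformly at rate $w_B$.
\item $\gap_{\RW}(w)$ is the gap of the random walk on $[n]$ performed by one label.
\item $\gap_{\KMP}(a,w)=\gap(\cL|_{\sP_2})$, where $\cL$ generates the KMP model with $\alpha\equiv a$ and block weights $w$. This is the gap of the discrete KMP process with two unlabeled particles \cite[Section 1.1.2]{CQS}.
\end{itemize}
For $\alpha\equiv a$, the KMP generator acts on the coefficients of linear functions as the generator of the random walk. Therefore
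\begin{equation}\label{eq:trivial}
\gap_{\KMP}(a,w)\le\gap_{\RW}(w),\qquad \gap_{\IP}(w)\le\gap_{\RW}(w).
\end{equation}
The conjecture of Alon and Puder states that $\gap_{\Un(n)}(w)=\gap_{\KMP}(1,w)$. Caputo's conjecture states that $\gap_{\IP}(w)=\gap_{\RW}(w)$.

\begin{theorem}[Unitary and orthogonal groups]\label{th:groups}
In both cases of \eqref{eq:cases}, for all $n\ge2$ and all nonnegative block weights $w$,
\[
\gap_G(w)=\min\big\{\gap_{\IP}(w),\ \gap_{\KMP}(a,w)\big\}.
\]
\end{theorem}

The content of the theorem is the lower bound. For $\Un(n)$, the upper bound is contained in \cite[Theorems 1.13 and 1.17]{AP}.

\subsubsection{Consequences}
We say that $w$ is a \emph{graph} if $w_B=0$ whenever $|B|>2$. By \cite[Theorem 1.1]{CLR}, every graph satisfies $\gap_{\IP}(w)=\gap_{\RW}(w)$. Together with \eqref{eq:trivial}, this gives the following.

\begin{corollary}[The Alon--Puder conjecture on graphs]\label{cor:AP}
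Let $w$ be a graph or, more generally, any hypergraph satisfying Caputo's conjecture. Then
\[
\gap_{\Un(n)}(w)=\gap_{\KMP}(1,w),\qquad \gap_{\SO(n)}(w)=\gap_{\KMP}(\tfrac12,w).
\]
In both cases the gap is attained by a polynomial of degree at most two in $|g_{11}|^2,\dots,|g_{n1}|^2$.
\end{corollary}

For $\Un(n)$, the gap is thus attained in one of the irreducible representations with highest weight $(1,0,\dots,0,-1)$ or $(2,0,\dots,0,-2)$; see \cite[Theorem 1.13]{AP}. Beyond graphs, the corollary applies for instance when every block of positive weight consists of a fixed set and at most two further sites, since Caputo's conjecture is known in that case \cite[Theorem 1.3]{AKP}.

The estimates of \cite{CQS} for the KMP model now carry over to the groups. For graphs, \cite[Theorem 1.4]{CQS} gives $\gap_{\KMP}(a,w)\ge\frac{2(na+1)}{n(2a+1)}\gap_{\RW}(w)$. Hence, on every weighted graph,
\begin{align*}
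\tfrac{2(n+1)}{3n}\,\gap_{\RW}(w)&\le\gap_{\Un(n)}(w)\le\gap_{\RW}(w),\\
\tfrac{n+2}{2n}\,\gap_{\RW}(w)&\le\gap_{\SO(n)}(w)\le\gap_{\RW}(w).
\end{align*}
The lower bounds are attained on the complete graph, where they give the known values $(n+1)/3$ from \cite{AP} and $(n+2)/4$ from \cite{CCL,Mas}. The upper bounds are attained on weighted segments, by \cite[Theorem 1.6]{CQS}.

\begin{remark}
The walks in \cite{AP} may also resample the phase of a single row. Such updates can only increase the gap, and they fix the functions used for the upper bound in Lemma \ref{lem:upper}. So they do not affect Theorem \ref{th:groups}.
\end{remark}

\subsection{Proof strategy and further remarks}

\subsubsection{Comparison with a shuffle}
Suppose that the sites are exchangeable. A function which has been averaged over a block is in particular symmetric in that block. So each of our dynamics is at least as fast as the \emph{shuffle}, which only permutes the contents of the sites of each block. The shuffle controls every nontrivial representation of the symmetric group, but it does nothing to symmetric functions. Therefore a mode $f$ which is slower than the shuffle must have a nonzero symmetrization $f_0$.

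From $f_0$ we build a linear map $T$, defined on quadratic polynomials on the simplex, such that $T^*f$ is at least as slow as $f$. The only estimate needed is $\|T\|\le1$. By symmetry it reduces to two scalar inequalities, which follow from the spectrum of the three-site system and the commutation of disjoint updates. Caputo \cite{Cap} used these same two inputs to compute the gap on the complete graph. The new ingredient is the map $T$, which allows for arbitrary weights.

\subsubsection{Splitting the sites}
In Theorem \ref{th:simplex} the sites are not exchangeable. We make them so by splitting each site into many pieces of equal weight, which reverses the quotient construction of \cite[Section 4]{CQS}. The blocks then become large, and on polynomials of a fixed degree the shuffle is asymptotically as fast as the random walk. For this reason the proof of Theorem \ref{th:simplex} uses neither the theorem of \cite{CLR} nor the hidden model. On the other hand it needs reversibility, so it says nothing about the nonreversible exchange models treated in \cite{CQS}.

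\subsubsection{Open problem}
The rows of a matrix cannot be split in this way, and the interchange process in Theorem \ref{th:groups} cannot be avoided. By that theorem, the conjecture of Alon and Puder holds for a hypergraph $w$ if and only if
\begin{equation}\label{eq:open}
\gap_{\IP}(w)\ge\gap_{\KMP}(1,w).
\end{equation}
What remains of their conjecture is therefore a statement about two finite Markov chains. We have not been able to prove \eqref{eq:open} for all hypergraphs.

\subsection*{Organization of the paper}
Section \ref{sec:comparison} contains the comparison principle. Theorem \ref{th:simplex} and Corollary \ref{cor:SIP} are proved in Section \ref{sec:simplex}, and Theorem \ref{th:groups} in Section \ref{sec:groups}.

\section{A comparison principle}\label{sec:comparison}

For $a>0$, write $(a)_j=a(a+1)\cdots(a+j-1)$ and set
\begin{equation}\label{eq:s-t}
s=\frac{a}{2(2a+1)}\in\big(0,\tfrac14\big),\qquad t_j=(-1)^j\frac{(a)_j}{(2a)_j},\quad j\ge0 .
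\end{equation}
Then $t_0=1$, $t_1=-\frac12$, $t_2=\frac12-s$, and $|t_j|$ is decreasing. In particular,
\begin{equation}\label{eq:t-bounds}
-\tfrac12\le t_j\le\tfrac12-s,\qquad j\ge1 .
\end{equation}
Throughout this section the set of sites is $[N]$, and we assume that
\begin{equation}\label{eq:N}
N\ge6,\qquad\text{or}\qquad N=5\ \text{ and }\ a\le1 .
\end{equation}
In both cases $N-4\ge2s(N-2)$. We denote by $\cE$ the set of pairs $e=\{x,y\}\subseteq[N]$, and by $\tau_e=\tau_{xy}$ the corresponding transpositions. For self-adjoint operators, $A\succeq A'$ means that $A-A'$ is positive semidefinite.

\subsection{Setting and statement}

\begin{definition}\label{def:system}
An \emph{$a$-system} is a nonzero finite-dimensional real Hilbert space $\sV$, with an orthogonal action of $\fS_N$ and orthogonal projections $(P_e)_{e\in\cE}$, such that:
\begin{enumerate}[(a)]
\item\label{it:a} $\sigma P_e\sigma^{-1}=P_{\sigma(e)}$ and $\tau_eP_e=P_e$ for all $\sigma\in\fS_N$ and $e\in\cE$;
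\item\label{it:b} $P_e$ and $P_{e'}$ commute whenever $e\cap e'=\varnothing$;
\item\label{it:c} every eigenvalue $t\ne1$ of $P_{12}\tau_{13}P_{12}$ satisfies $t\le\frac12-s$;
\item\label{it:d} no nonzero vector is fixed by all the $P_e$.
\end{enumerate}
\end{definition}

To each block $B$ we attach four orthogonal projections.
\begin{itemize}
\item $S_B$ is the average of the permutations in $\fS_B$.
\item $P_B$ is the projection onto $\bigcap_{e\subseteq B}\ran P_e$.
\item $R_B=S_B-P_B$. This is a projection because $\ran P_B\subseteq\ran S_B$, by \ref{it:a}.
\item $Z_B$ is the projection onto $\sum_{e\subseteq B}\ran R_e$.
\end{itemize}
The range of $Z_B$ is $\fS_B$-invariant, so $Z_B$ commutes with $S_B$. A vector in $\ran S_B$ is fixed by all the $P_e$ with $e\subseteq B$ exactly when it is killed by $Z_B$. Hence
\begin{equation}\label{eq:RZ}
R_B=S_BZ_B .
\end{equation}

Given two families of nonnegative block weights $w$ and $w'$, define
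\begin{equation}\label{eq:H-def}
H_{\sh}=\sum_Bw_B(I-S_B),\qquad
H=\sum_B\big(w_B(I-P_B)+w'_BZ_B\big).
\end{equation}
Thus $H=H_{\sh}+\sum_B(w_BR_B+w'_BZ_B)$. Let $\lambda_{\sh}(\sV)$ be the smallest eigenvalue of $H_{\sh}$ on the orthogonal complement of the $\fS_N$-invariant vectors. We set $\lambda_{\sh}(\sV)=\infty$ if this complement is trivial.

The reference system is the space of pure quadratic polynomials
\[
\sV^\circ=\sP_2\ominus\sP_1\subseteq L^2(\Dir(a,\dots,a)),
\]
where $\fS_N$ permutes the coordinates and $P_e^\circ=\mu_e$. It is an $a$-system by Lemma \ref{lem:poly-system} below. We mark its operators with a superscript $\circ$.

\begin{theorem}[Comparison]\label{th:comparison}
Assume \eqref{eq:N}. For every $a$-system and all nonnegative weights $w,w'$,
\[
\min\spec H\ \ge\ \min\big\{\lambda_{\sh}(\sV),\ \min\spec H^\circ\big\}.
\]
\end{theorem}

\subsection{Polynomials and the reference system}
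In this subsection $\mu=\Dir(a,\dots,a)$ on $N$ sites.

\begin{lemma}\label{lem:poly-system}
The spaces $\sP_k\ominus\sP_0$, $k\ge1$, and $\sV^\circ$ are $a$-systems with $P_e=\mu_e$. In these systems $P_B=\mu_B$ for every block $B$.
\end{lemma}

\begin{proof}
These spaces are invariant under permutations and under every $\mu_B$. For $e=\{x,y\}$, the operator $\mu_e$ averages over the replacement of $(\eta_x,\eta_y)$ by $(\eta_x+\eta_y)(U,1-U)$, with $U\sim\Beta(a,a)$. This gives \ref{it:a} and \ref{it:b}. A polynomial fixed by all the $\mu_e$ with $e\subseteq B$ depends on $(\eta_x)_{x\in B}$ only through $\eta(B)$. This gives $P_B=\mu_B$ and, for $B=[N]$, property \ref{it:d}.

For \ref{it:c}, an eigenfunction with eigenvalue $t\ne0$ lies in $\ran\mu_{12}$, so it is a polynomial in the free variables $\eta_3,\dots,\eta_N$. For every polynomial $p=p(\eta_4,\dots,\eta_N)$,
\[
\mu_{12}\tau_{13}\big(\eta_3^jp\big)=\frac{(a)_j}{(2a)_j}\,(1-\eta_3-\dots-\eta_N)^j\,p .
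\]
Comparing the leading coefficients in $\eta_3$ shows that $t=t_j$ for some $j$. We conclude by \eqref{eq:t-bounds}.
\end{proof}

Let $A_1$ and $A_2$ be the $0$--$1$ matrices on $\cE\times\cE$ which record, respectively, the pairs sharing exactly one site and the disjoint pairs. The space $\R^{\cE}$ is the orthogonal sum of three subspaces:
\begin{itemize}
\item the constant functions;
\item the functions $\{x,y\}\mapsto\phi_x+\phi_y$ with $\sum_x\phi_x=0$;
\item the functions $\varphi$ with $\sum_{y\neq x}\varphi_{\{x,y\}}=0$ for all $x$.
\end{itemize}
On these subspaces $A_1$ acts as $2(N-2)$, $N-4$ and $-2$, while $I+A_1+A_2$ is the all-ones matrix. Hence $I+r_1A_1+r_2A_2$ acts on them as the scalars
\begin{equation}\label{eq:gamma}
\begin{aligned}
\gamma_0(r_1,r_2)&=1+2(N-2)r_1+\tbinom{N-2}{2}r_2,\\
\gamma_1(r_1,r_2)&=1+(N-4)r_1-(N-3)r_2,\\
\gamma_2(r_1,r_2)&=1-2r_1+r_2 .
\end{aligned}
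\end{equation}
Write $\gamma_j^\circ=\gamma_j(s,0)$. These three numbers are positive.

\begin{lemma}\label{lem:reference}
For $e=\{x,y\}$, let $q_e^\circ=a(\eta_x^2+\eta_y^2)-2(a+1)\eta_x\eta_y$. Then $(q^\circ_e)_{e\in\cE}$ is a basis of $\sV^\circ$, and $\ran R_e^\circ=\R q_e^\circ$. The Gram matrix of this basis is a positive multiple of $I+sA_1$.
\end{lemma}

\begin{proof}
For $U\sim\Beta(a,a)$ we have $\E U^2=\frac12-s$ and $\E[U(1-U)]=s$. It follows that $\mu_eq_e^\circ=0$. The space $S_e\sP_2$ is spanned by $q_e^\circ$ and by polynomials fixed by $\mu_e$. So $S_e-\mu_e$ maps $\sP_2$ onto $\R q^\circ_e$. Since it is self-adjoint and kills $\sP_1$, we get $q_e^\circ\in\sV^\circ$ and $\ran R_e^\circ=\R q_e^\circ$.

The moments of total degree four of $\eta$ equal those of independent $\mathrm{Gamma}(a,1)$ variables $X_1,\dots,X_N$, divided by $(Na)_4$. So we may compute the Gram matrix with $X$ in place of $\eta$. Let $L(X_1)=X_1^2-2(a+1)X_1+a(a+1)$. This Laguerre polynomial is orthogonal to $1$ and $X_1$, and has second moment $2a(a+1)$. Moreover,
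\[
q^\circ_{12}(X)=a\big(L(X_1)+L(X_2)\big)-2(a+1)(X_1-a)(X_2-a).
\]
Since $X_1$ has variance $a$, we obtain
\[
\E\big[(q_{12}^\circ)^2\big]=4a^2(a+1)(2a+1),\qquad \E[q^\circ_{12}q^\circ_{13}]=2a^3(a+1),\qquad \E[q^\circ_{12}q^\circ_{34}]=0 .
\]
The ratio of the second number to the first is $s$. The matrix $I+sA_1$ is invertible and $\dim\sV^\circ=\binom{N+1}2-N=|\cE|$, so the $q_e^\circ$ form a basis.
\end{proof}

\subsection{The transfer map}
We now show that the Gram matrix of Lemma \ref{lem:reference} is extremal among all $a$-systems. The first step adapts the argument of \cite[Section 1.1]{Cap}.

\begin{lemma}\label{lem:correlations}
Let $v\ne0$ be an $\fS_N$-invariant vector of an $a$-system, and let $q_e=(I-P_e)v$. Then $q_e\in\ran R_e$, and the Gram matrix of $(q_e)_{e\in\cE}$ is a positive multiple of $I+r_1A_1+r_2A_2$, with
\[
r_1\ge s,\qquad r_2\ge0 .
\]
\end{lemma}

\begin{proof}
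Since $S_ev=v$, we have $q_e=R_ev$. By \ref{it:a}, $\sigma q_e=q_{\sigma(e)}$, and then \ref{it:d} shows that $q_e\ne0$. This gives the form of the Gram matrix. By \ref{it:b}, $(I-P_{12})(I-P_{34})$ is an orthogonal projection, so $r_2\ge0$.

The operator $\Delta=3I-P_{12}-P_{13}-P_{23}$ commutes with $\fS_{\{1,2,3\}}$. Let $y$ be an $\fS_{\{1,2,3\}}$-invariant eigenvector of $\Delta$ with eigenvalue $\kappa$, and let $z=P_{12}y$. By \ref{it:a},
\[
P_{23}y=\tau_{13}z,\qquad P_{13}y=\tau_{12}\tau_{13}z .
\]
If $z=0$, then $\kappa=3$. Otherwise we apply $P_{12}$ to $\Delta y=\kappa y$ and use $P_{12}\tau_{12}=P_{12}$, which gives
\[
\kappa z=2z-2P_{12}\tau_{13}P_{12}\,z .
\]
By \ref{it:c}, either $\kappa=0$ or $\kappa\ge1+2s$. In all cases $\kappa^2\ge(1+2s)\kappa$. Expanding $v$ in such eigenvectors, we get
\[
(3+6r_1)\|q_{12}\|^2=\|\Delta v\|^2\ge(1+2s)\scal{v}{\Delta v}=3(1+2s)\|q_{12}\|^2 .
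\]
Hence $r_1\ge s$.
\end{proof}

\begin{lemma}\label{lem:ratios}
If $r_1\ge s$ and $r_2\ge0$, then
\[
\frac{\gamma_j(r_1,r_2)}{\gamma_0(r_1,r_2)}\le\frac{\gamma_j^\circ}{\gamma_0^\circ},\qquad j=1,2 .
\]
\end{lemma}

\begin{proof}
Write $\gamma_j=\gamma_j(r_1,r_2)$. From \eqref{eq:gamma},
\begin{align*}
\gamma_1^\circ\gamma_0-\gamma_0^\circ\gamma_1&=N(r_1-s)+\Big[\tbinom{N-2}2\gamma_1^\circ+(N-3)\gamma_0^\circ\Big]r_2,\\
\gamma_2^\circ\gamma_0-\gamma_0^\circ\gamma_2&=2(N-1)(r_1-s)+\tfrac{N-1}2\big[N-4-2s(N-2)\big]r_2 .
\end{align*}
Both expressions are nonnegative, the second one by \eqref{eq:N}.
\end{proof}

\begin{proposition}[Transfer map]\label{pr:transfer}
Let $f_0\ne0$ be an $\fS_N$-invariant vector of an $a$-system $\sV$. There is a linear map $T:\sV^\circ\to\sV$ which commutes with $\fS_N$ and satisfies
\[
\|T\|\le1,\qquad \|T^*f_0\|=\|f_0\|,\qquad T(\ran R_e^\circ)\subseteq\ran R_e\quad\text{for all }e\in\cE .
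\]
\end{proposition}

\begin{proof}
The operator $\sum_e(I-P_e)$ commutes with $\fS_N$, and it is invertible by \ref{it:d}. So there is an invariant vector $v\neq0$ with
\[
f_0=\sum_{e\in\cE}q_e,\qquad q_e=(I-P_e)v .
\]
Choose $c>0$ so that $f_0^\circ=c\sum_eq_e^\circ$ has the same norm as $f_0$, and define $T(cq_e^\circ)=q_e$. By Lemmas \ref{lem:reference} and \ref{lem:correlations}, $T$ is well defined, commutes with $\fS_N$, and maps $\ran R_e^\circ$ into $\ran R_e$.

Let $\Gamma$ and $\Gamma^\circ$ be the Gram matrices of $(q_e)$ and $(cq_e^\circ)$. Both act as scalars on the three subspaces of $\R^{\cE}$ listed before \eqref{eq:gamma}. By the choice of $c$, they agree on the constants. By Lemmas \ref{lem:correlations} and \ref{lem:ratios}, the eigenvalue of $\Gamma$ is at most that of $\Gamma^\circ$ on the other two subspaces. Hence $\Gamma\preceq\Gamma^\circ$, which means $\|T\|\le1$.

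Finally, $Tf_0^\circ=f_0$ gives $\|f_0\|^2=\scal{T^*f_0}{f_0^\circ}\le\|T^*f_0\|\,\|f_0\|$. Together with $\|T^*\|\le1$, this yields $\|T^*f_0\|=\|f_0\|$.
\end{proof}

\subsection{Proof of Theorem \ref{th:comparison}}
Let $\lambda=\min\spec H\ge0$, and let $f$ be a corresponding eigenvector. We may assume that $\lambda<\lambda_{\sh}(\sV)$. Since $H\succeq H_{\sh}$, the symmetrization $f_0=S_{[N]}f$ is then nonzero. Let $T$ be given by Proposition \ref{pr:transfer}, and set
\[
f^\circ=T^*f\in\sV^\circ .
\]

We first compare the shuffles. Write $f=f_0+\sum_if_i$, where the $f_i$ are eigenvectors of $H_{\sh}$ with distinct eigenvalues $\nu_i\ge\lambda_{\sh}(\sV)>\lambda$. As $T^*$ commutes with $\fS_N$, we have $H^\circ_{\sh}T^*=T^*H_{\sh}$. So $T^*f_0$ and the $T^*f_i$ lie in distinct eigenspaces of $H_{\sh}^\circ$, and they are mutually orthogonal. In particular $f^\circ\ne0$, and
\begin{equation}\label{eq:step1}
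\begin{aligned}
\scal{f^\circ}{(H^\circ_{\sh}-\lambda)f^\circ}
&=-\lambda\|T^*f_0\|^2+\sum_i(\nu_i-\lambda)\|T^*f_i\|^2\\
&\le-\lambda\|f_0\|^2+\sum_i(\nu_i-\lambda)\|f_i\|^2=\scal{f}{(H_{\sh}-\lambda)f}.
\end{aligned}
\end{equation}

Next we compare the remaining terms. By Proposition \ref{pr:transfer}, $T$ maps $\ran Z_B^\circ$ into $\ran Z_B$. By \eqref{eq:RZ} and $TS_B^\circ=S_BT$, it also maps $\ran R_B^\circ$ into $\ran R_B$. For $Y\in\{R_B,Z_B\}$ this says $TY^\circ=YTY^\circ$, or equivalently $Y^\circ T^*=Y^\circ T^*Y$. Therefore
\begin{equation}\label{eq:step2}
\scal{f^\circ}{Y^\circ f^\circ}=\|Y^\circ T^*Yf\|^2\le\|Yf\|^2=\scal{f}{Yf}.
\end{equation}
Adding \eqref{eq:step1} and the inequalities \eqref{eq:step2}, with weights $w_B$ and $w_B'$, we obtain
\[
\scal{f^\circ}{(H^\circ-\lambda)f^\circ}\le\scal{f}{(H-\lambda)f}=0 .
\]
Hence $\min\spec H^\circ\le\lambda$. \qed

\section{Aldous' phenomenon on the simplex}\label{sec:simplex}

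In this section we prove Theorem \ref{th:simplex} and Corollary \ref{cor:SIP}. We assume \eqref{eq:H} throughout, and write
\[
\gap_k=\gap(\cL|_{\sP_k}),\qquad w_B=h_B(1),\qquad w'_B=h_B(2)-h_B(1).
\]
We first treat equal site weights and large blocks, and then reduce the general case to this one.

\subsection{Polynomial layers and equal site weights}\label{sec:layers}
A monomial in $\eta$ can be written as $\eta(B)^j\,p(U^B)\,m(\eta^{B^c})$, where $p$ and $m$ are monomials and $p$ has degree $j$. By independence, $\Pi_\ell^B$ acts only on $p$. It replaces $p$ by its component along the orthogonal polynomials of degree $\ell$ for the law of $U^B$. This component vanishes if $\ell>j$. Otherwise its product with $\eta(B)^j$ is a polynomial of degree at most $j$ in $\eta$. This proves that $\Pi^B_\ell$ preserves $\sP_k$ and vanishes on it for $\ell>k$. It also shows that
\begin{equation}\label{eq:rank}
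\dim\big(\Pi_2^B\sP_2\big)=\tbinom{|B|+1}{2}-|B|=\tbinom{|B|}2 .
\end{equation}

\begin{lemma}\label{lem:homogeneous}
Suppose that there are $N\ge6$ sites and that $\alpha\equiv a$. Then, for every $k\ge1$,
\[
\gap_k\ge\min\big\{\lambda_{\sh}(\sP_k\ominus\sP_0),\ \gap_2\big\}.
\]
\end{lemma}

\begin{proof}
By \eqref{eq:H},
\begin{equation}\label{eq:two-layers}
-\cL\succeq\sum_B\Big(w_B(I-\mu_B)+w'_B(I-\Pi^B_{\le1})\Big),
\end{equation}
with equality on $\sP_2$. Let $e=\{x,y\}\subseteq B$. On a function which is affine in $U^B$, both $S_e$ and $\mu_e$ replace $U_x^B$ and $U^B_y$ by their average. So $R_e\Pi^B_{\le1}=0$, and therefore $Z_B\preceq I-\Pi^B_{\le1}$. By Lemma \ref{lem:poly-system}, we get $-\cL\succeq H$ on the $a$-system $\sP_k\ominus\sP_0$.

On $\sV^\circ$ we have $I-\Pi^B_{\le1}=\Pi^B_2$, which has rank at most $\binom{|B|}2$ by \eqref{eq:rank}. The smaller projection $Z_B^\circ$ has rank $\binom{|B|}2$ by Lemma \ref{lem:reference}, so the two coincide. Thus $H^\circ=-\cL|_{\sV^\circ}$ and $\min\spec H^\circ\ge\gap_2$. The claim follows from Theorem \ref{th:comparison}.
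\end{proof}

\subsection{Shuffling large blocks}
The next lemma is an asymptotic form of Caputo's conjecture for a fixed number of particles. As in \cite{KS1}, the proof freezes all the particles but one.

\begin{lemma}\label{lem:large-blocks}
In the setting of Lemma \ref{lem:homogeneous}, let $M>k$ and suppose that $|B|\ge M$ whenever $w_B>0$. Then
\[
\lambda_{\sh}(\sP_k\ominus\sP_0)\ge\gap_1-\frac{k}{M-k}\sum_Bw_B .
\]
\end{lemma}

\begin{proof}
Write $\lambda_{\sh}=\lambda_{\sh}(\sP_k\ominus\sP_0)$. Let $\Xi_j$ be the set of $j$-tuples of distinct sites, with $\Xi_0$ a single point. As a representation of $\fS_N$, the space $\sP_k$ is a quotient of $\R^{[N]^k}$, which is a direct sum of copies of $\R^{\Xi_j}$ with $j\le k$.

Since $H_{\sh}$ belongs to the group algebra, $\lambda_{\sh}$ is an eigenvalue of $H_{\sh}$ in a nontrivial irreducible constituent of $\sP_k$. Embed this constituent in $\R^{\Xi_j}$ with $j$ minimal, so that $1\le j\le k$. The functions which do not depend on the last entry form a copy of $\R^{\Xi_{j-1}}$. By minimality, the constituent is orthogonal to them. We thus obtain a unit vector $\psi\in\R^{\Xi_j}$ with
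\[
\scal{\psi}{H_{\sh}\psi}=\lambda_{\sh},\qquad \sum_{y\notin\zeta}\psi(\zeta,y)=0\quad\text{for all }\zeta\in\Xi_{j-1}.
\]
Set $\psi(\zeta,y)=0$ if $y$ is an entry of $\zeta$.

On linear functions, $\cL$ acts as the generator of the random walk with block weights $w$. So every $\phi\in\R^N$ with $\sum_y\phi(y)=0$ satisfies
\begin{equation}\label{eq:RW-poincare}
\gap_1\sum_y\phi(y)^2\le\sum_Bw_B\min_{c\in\R}\sum_{y\in B}(\phi(y)-c)^2 .
\end{equation}
Fix $\zeta$ and a block $B$ with $w_B>0$. The function $(S_B\psi)(\zeta,\cdot)$ takes a constant value $c$ on $B\setminus\zeta$. Since $|B\cap\zeta|\le k$ and $|B\setminus\zeta|\ge M-k$,
\[
\sum_{y\in B}(\psi(\zeta,y)-c)^2\le\sum_{y\in B\setminus\zeta}(\psi-S_B\psi)(\zeta,y)^2+\frac k{M-k}\sum_{y\in B\setminus\zeta}(S_B\psi)(\zeta,y)^2 .
\]
We apply \eqref{eq:RW-poincare} to $\phi=\psi(\zeta,\cdot)$ and sum over $\zeta$. This gives
\[
\gap_1\le\sum_Bw_B\Big(\|\psi-S_B\psi\|^2+\frac k{M-k}\|S_B\psi\|^2\Big)\le\lambda_{\sh}+\frac k{M-k}\sum_Bw_B . \qedhere
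\]
\end{proof}

\subsection{Splitting the sites}
We return to $n$ sites, and suppose that $\alpha_x=m_xa$ for some $a>0$ and positive integers $m_x$. Let $N=\sum_xm_x$, and fix a partition $[N]=N_1\sqcup\dots\sqcup N_n$ with $|N_x|=m_x$. For $B\subseteq[n]$, let $\bar B=\bigcup_{x\in B}N_x$.

The \emph{split model} is the operator \eqref{eq:gen} on $N$ sites of weight $a$, with rates $h_B$ on each block $\bar B$, $|B|\ge 2$, and rates zero on all other blocks. We mark its objects with a bar. The following lemma extends the argument of \cite[Proposition 4.2]{CQS} from the KMP model to the operators \eqref{eq:gen}.

\begin{lemma}\label{lem:split}
For every $k\ge1$, we have $\overline{\gap}_k=\gap_k$.
\end{lemma}

\begin{proof}
Under $\bar\mu$ we may write $\bar\eta_i=\eta_xV_i$ for $i\in N_x$. Here $\eta\sim\mu$, each vector $(V_i)_{i\in N_x}$ has law $\Dir(a,\dots,a)$, and these $n+1$ vectors are independent. Let $E_x$ integrate out $(V_i)_{i\in N_x}$. The $E_x$ are commuting orthogonal projections which preserve $\bar{\sP}_k$. Their product $E$ maps $\bar{\sP}_k$ onto $\sP_k$, viewed as a space of functions of $\eta$.

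The range of $\bar\Pi^{\bar B}_{\le\ell}$ is spanned by products of a polynomial of degree at most $\ell$ in $\bar U^{\bar B}$ and a function of $\bar\eta^{\bar B^c}$. Note that $\bar U^{\bar B}_i=U^B_xV_i$ for $i\in N_x$ and $x\in B$. So if $x\in B$, then $E_x$ acts on the first factor without raising its degree. If $x\notin B$, it acts on the second factor only. In both cases $E_x$ preserves the range of $\bar\Pi^{\bar B}_{\le\ell}$, and hence commutes with this projection. Moreover, $E$ maps this range onto $\ran\Pi^B_{\le\ell}$. It follows that $\bar\Pi^{\bar B}_{\le\ell}$ and $\Pi^B_{\le\ell}$ agree on functions of $\eta$. Thus $\bar\cL$ commutes with every $E_x$ and restricts to $\cL$ on $\sP_k$.

The space $\bar{\sP}_k\ominus\sP_k$ is an orthogonal sum of joint eigenspaces of $E_1,\dots,E_n$. Each of them is $\bar\cL$-invariant, and on each of them some $E_x$ vanishes. There $\bar\mu_{\bar B}=\bar\mu_{\bar B}E_x=0$ for all $B\ni x$. By \eqref{eq:H}, on that eigenspace
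\[
-\bar\cL\succeq\Big(\sum_{B\ni x}w_B\Big)I .
\]
On the other hand, the test function $\eta_x-\mu(\eta_x)$ shows that $\gap_k\le\gap_1\le\sum_{B\ni x}w_B$. So $\bar{\sP}_k\ominus\sP_k$ contributes no eigenvalue smaller than $\gap_k$.
\end{proof}

\subsection{Proof of Theorem \ref{th:simplex} and Corollary \ref{cor:SIP}}

\begin{proof}[Proof of Theorem \ref{th:simplex}]
Fix $k\ge2$. We have to show that $\gap_k\ge\gap_2$.

Suppose first that $\alpha_x=p_x/q$ with positive integers $p_x$ and $q$. For an integer $M>k$, split the sites with $a=1/(qM)$ and $m_x=Mp_x$. The split model has $N\ge2M\ge6$ sites, and its active blocks have at least $M$ sites. Lemmas \ref{lem:homogeneous}, \ref{lem:large-blocks} and \ref{lem:split} give
\[
\gap_k\ge\min\Big\{\gap_1-\frac k{M-k}\sum_Bw_B,\ \gap_2\Big\}.
\]
Here only the fraction depends on $M$. Letting $M\to\infty$ and using $\gap_1\ge\gap_2$ proves the claim for rational $\alpha$.

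Now keep the rates $h$ fixed and let $\alpha$ vary. The Dirichlet moments are continuous in $\alpha$. Hence so is the matrix of each $\Pi^B_\ell$ in a fixed basis of $\sP_k$. Since $\gap_k$ is the second smallest eigenvalue of $-\cL|_{\sP_k}$, counted with multiplicity, it is continuous in $\alpha$. The inequality $\gap_k\ge\gap_2$ therefore extends to all positive site weights.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:SIP}]
Fix $x<y$, and let $U=\eta_x/(\eta_x+\eta_y)$. With the other coordinates held fixed, the expression in braces in \eqref{eq:BEP} equals
\[
U(1-U)\,\partial_U^2+\big(\alpha_x(1-U)-\alpha_yU\big)\,\partial_U .
\]
This is the Jacobi operator of $\Beta(\alpha_x,\alpha_y)$. It multiplies the orthogonal polynomial of degree $\ell$ by $-\ell(\ell+\alpha_x+\alpha_y-1)$. These rates satisfy \eqref{eq:H}, so Theorem \ref{th:simplex} gives $\gap(\cL^{\BEP}|_{\sP_k})=\gap(\cL^{\BEP}|_{\sP_2})$ for all $k\ge2$.

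It remains to recall the intertwining with the inclusion process \cite{GKRV,KS1}. Write $\eta^\xi=\prod_x\eta_x^{\xi_x}$ and $\xi!=\prod_x\xi_x!$. The map $\psi\mapsto\widehat\psi=\sum_{\xi}\psi(\xi)\,\eta^\xi/\xi!$ is a linear isomorphism from the functions on $k$-particle configurations onto $\sP_k$. From
\[
\cL^{\BEP}\eta^\xi=\sum_{x\ne y}c_{xy}\,\xi_x\Big\{(\alpha_x+\xi_x-1)\,\eta^{\xi-\delta_x+\delta_y}-(\alpha_y+\xi_y)\,\eta^\xi\Big\}
\]
we get $\cL^{\BEP}\widehat\psi=\widehat{L_k^{\SIP}\psi}$. Hence $\gap(L_k^{\SIP})=\gap(\cL^{\BEP}|_{\sP_k})$ for every $k$.
\end{proof}

\section{Aldous' phenomenon on the unitary and orthogonal groups}\label{sec:groups}

In this section we prove Theorem \ref{th:groups}. We fix $(G,a)$ as in \eqref{eq:cases} and the weights $w$, and set
\[
\lambda_*=\min\big\{\gap_{\IP}(w),\gap_{\KMP}(a,w)\big\}\le\gap_{\RW}(w).
\]
Let $D$ be the group of diagonal matrices in $G$. We use two elementary facts. The group $G_B$ is generated by the $G_e$ with $e\subseteq B$. Every permutation in $\fS_B$ is represented by a signed permutation matrix in $G_B$, which is unique up to an element of $D$.

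\subsection{The upper bound}
For $\Un(n)$ the next lemma is due to Alon and Puder \cite{AP}. We give a direct proof which covers both groups.

\begin{lemma}\label{lem:upper}
We have $\gap_G(w)\le\lambda_*$.
\end{lemma}

\begin{proof}
The first column of a Haar matrix is uniform on the unit sphere, so $\eta=(|g_{x1}|^2)_{x\in[n]}$ has law $\Dir(a,\dots,a)$. Multiplication by a Haar element of $G_B$ makes $(g_{x1})_{x\in B}$ uniform on the sphere of the same radius. So $\cG$ acts on functions of $\eta$ as the KMP generator, and $\gap_G(w)\le\gap_{\KMP}(a,w)$.

Next, for $\sigma\in\fS_n$, let
\[
F_\sigma(g)=\sgn(\sigma)\,\overline{\det g}\,\prod_{x\in[n]}g_{\sigma(x),x}.
\]
Evaluating at signed permutation matrices shows that these functions are linearly independent. Their sum is $|\det g|^2=1$. For a map $\varphi:B\to B$, put
\[
\Theta(\varphi)=\int_{G_B}\overline{\det u}\,\prod_{z\in B}u_{z,\varphi(z)}\,\dd u .
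\]
Multiplying $u$ on the left by a signed transposition of determinant one gives $\Theta(\varphi\circ\tau_e)=-\Theta(\varphi)$ for $e\subseteq B$. Moreover, $\sum_{\varphi\in\fS_B}\sgn(\varphi)\Theta(\varphi)=1$. Hence $\Theta(\varphi)=\sgn(\varphi)/|B|!$ if $\varphi$ is a bijection, and $\Theta(\varphi)=0$ otherwise. Expanding the matrix product, we find
\[
\int_{G_B}F_\sigma(ug)\,\dd u=\frac1{|B|!}\sum_{\varphi\in\fS_B}F_{\varphi\sigma}(g).
\]
Thus $\cG$ acts on the span of the $F_\sigma$ as the generator of the interchange process, and constants correspond to constants. This gives $\gap_G(w)\le\gap_{\IP}(w)$.
\end{proof}

\subsection{Reduction to vectors fixed by the diagonal}
Let $\pi$ be a nontrivial irreducible unitary representation of $G$ on a space $V$. Define
\[
P_B=\int_{G_B}\pi(u)\,\dd u,\qquad H_\pi=\sum_Bw_B(I-P_B).
\]
Here $P_B$ is the orthogonal projection onto the $G_B$-fixed vectors. By the Peter--Weyl theorem, the lower bound in Theorem \ref{th:groups} amounts to
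\begin{equation}\label{eq:goal}
H_\pi\succeq\lambda_*I\qquad\text{for every such }\pi .
\end{equation}

Say that $B$ \emph{crosses} a set $J$ if it meets both $J$ and $[n]\setminus J$. Testing the random walk on the centered indicator of $J$ gives
\begin{equation}\label{eq:cut}
\gap_{\RW}(w)\le\sum_{B\text{ crosses }J}w_B,\qquad \varnothing\ne J\subsetneq[n].
\end{equation}

Let $\sV\subseteq V$ be the space of $D$-fixed vectors. The group $D$ normalizes each $G_B$, so $\pi(D)$ commutes with each $P_B$. In particular $\sV$ is invariant under the $P_B$. For $\Un(n)$, the following reduction is a form of \cite[Theorem 1.10]{AP}.

\begin{lemma}\label{lem:weights}
On $V\ominus\sV$ we have $H_\pi\succeq\gap_{\RW}(w)I$.
\end{lemma}

\begin{proof}
It suffices to consider the subspace on which $D$ acts by a nontrivial character $\chi$. For $\Un(n)$, let $J=\{x\}$, where $\chi$ depends on the $x$-th diagonal entry. For $\SO(n)$, write $\chi(d)=\prod_{x\in J}d_{xx}$ with $\varnothing\ne J\subsetneq[n]$. In both cases, if $B$ crosses $J$, there is $d\in D\cap G_B$ with $\chi(d)\ne1$. On the subspace considered, $P_B=P_B\pi(d)=\chi(d)P_B$, so $P_B=0$. The claim follows from \eqref{eq:cut}.
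\end{proof}

It remains to prove \eqref{eq:goal} on $\sV$, and we may assume that $\sV\ne\{0\}$. The signed permutation matrices induce a unitary action of $\fS_n$ on $\sV$.

\subsection{Three sites}
The three-site spectrum on $\sV$ is governed by the same numbers $t_j$ as on the simplex. The one-dimensional operator which appears in the proof is the one analyzed in \cite{CCL,Cap}.

\begin{lemma}\label{lem:three}
Let $n\ge3$. Every nonzero eigenvalue of $P_{12}\tau_{13}P_{12}$ on $\sV$ is one of the numbers $t_j$ in \eqref{eq:s-t}.
\end{lemma}

\begin{proof}
Let $z\in\sV$ be an eigenvector with eigenvalue $t\ne0$, so that $P_{12}z=z$. Consider the function $\Phi(g)=\scal{\pi(g)z}{z}$ on $G_{\{1,2,3\}}$. It is invariant on both sides under $G_{\{1,2\}}$ and $D\cap G_{\{1,2,3\}}$. These two groups generate the stabilizer of the third coordinate line, whose double cosets are indexed by $|g_{33}|^2\in[0,1]$. Thus $\Phi(g)=p(|g_{33}|^2)$ for a continuous function $p$ with $p(1)=\|z\|^2\ne0$.

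The eigenvalue equation gives $t\,\Phi(g)=\int_{G_{\{1,2\}}}\Phi(gu\tau_{13})\,\dd u$. For $u$ Haar distributed on $G_{\{1,2\}}$, the variable $|(gu\tau_{13})_{33}|^2=|(gu)_{31}|^2$ has the law of $(1-|g_{33}|^2)U$, with $U\sim\Beta(a,a)$. Hence $tp=\cK p$, where
\[
\cK p(y)=\E\big[p((1-y)U)\big].
\]
If $(\eta_1,\eta_2,\eta_3)\sim\Dir(a,a,a)$, then $\cK p(\eta_3)=\E[p(\eta_1)\mid\eta_3]$. By exchangeability, $\cK$ is a self-adjoint contraction on $L^2(\Beta(a,2a))$. It maps $y^j$ to $t_jy^j$ plus terms of lower degree. So the orthogonal polynomials form a complete system of eigenfunctions, with eigenvalues $t_j$. Since $p\ne0$ in this space, $t=t_j$ for some $j$.
\end{proof}

\subsection{Proof of Theorem \ref{th:groups}}
By Lemmas \ref{lem:upper} and \ref{lem:weights}, we only need \eqref{eq:goal} on $\sV$.

\subsubsection*{The case $n\ge5$}
Since $a\le1$, condition \eqref{eq:N} holds with $N=n$. Regard $\sV$ as a real Hilbert space. We check that it is an $a$-system.
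\begin{itemize}
\item Property \ref{it:a} holds because the signed permutation matrices permute the groups $G_e$, and $\tau_e$ is represented in $G_e$.
\item Property \ref{it:b} holds because $G_e$ and $G_{e'}$ commute when $e$ and $e'$ are disjoint.
\item Property \ref{it:c} follows from Lemma \ref{lem:three} and \eqref{eq:t-bounds}.
\item Property \ref{it:d} holds because the $G_e$ generate $G$ and $\pi$ has no nonzero fixed vector.
\end{itemize}
The $G_e$ with $e\subseteq B$ generate $G_B$, so the projections $P_B$ agree with those of Section \ref{sec:comparison}.

Take $w'=0$ in \eqref{eq:H-def}. Then $H=H_\pi|_{\sV}$. By Lemma \ref{lem:poly-system}, $-H^\circ$ is the KMP generator on $\sV^\circ$, so $\min\spec H^\circ\ge\gap_{\KMP}(a,w)$. Every nontrivial irreducible representation of $\fS_n$ occurs in the mean-zero functions on $\fS_n$, so $\lambda_{\sh}(\sV)\ge\gap_{\IP}(w)$. Theorem \ref{th:comparison} now gives \eqref{eq:goal}.

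\subsubsection*{The case $n\le4$}
If $n=2$, then $P_{[2]}=0$ and $H_\pi=w_{[2]}I=\gap_{\RW}(w)I$. Let $n\in\{3,4\}$.

Suppose first that $P_B\ne0$ on $V$ for some block with $|B|=n-1$. By Frobenius reciprocity, $\pi$ occurs in the mean-zero square-integrable functions on the unit sphere of $\C^n$ or $\R^n$. We argue as in \cite[Section 2.3]{CQS}. On the sphere, $P_B$ is the conditional expectation given the coordinates outside $B$. Let $E_x$ average over the phase, or the sign, of the $x$-th coordinate. These projections commute with each other and with all the $P_B$. On a joint eigenspace where $E_x=0$, we have $P_B=0$ for all $B\ni x$, so \eqref{eq:cut} gives the lower bound $\gap_{\RW}(w)$. The remaining joint eigenspace consists of the functions of the squared moduli. There the dynamics is the KMP model, whose gap is $\gap_{\KMP}(a,w)$ by Theorem \ref{th:simplex}. This proves \eqref{eq:goal}.

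Suppose now that $P_B=0$ whenever $|B|\ge n-1$. If $n=3$, then $H_\pi=(\sum_Bw_B)I$, and \eqref{eq:cut} concludes the proof.

Let $n=4$. A vector $z\in\sV$ fixed by $P_{12}\tau_{13}P_{12}$ is fixed by both $P_{12}$ and $\tau_{13}$. It is then fixed by $G_{\{1,2,3\}}$, so $z=0$. By Lemma \ref{lem:three} and \eqref{eq:t-bounds}, $\|P_{12}\tau_{13}P_{12}\|\le\frac12$ on $\sV$. Since $P_{12}P_{23}P_{12}=(P_{12}\tau_{13}P_{12})^2$, we obtain by symmetry
\[
\|P_eP_{e'}\|\le\tfrac12\qquad\text{on $\sV$, whenever }|e\cap e'|=1 .
\]
Let $e_1,\dots,e_m$ be distinct and pairwise intersecting pairs. The operator $\sum_iP_{e_i}$ has the same norm as the block matrix $(P_{e_i}P_{e_j})_{i,j}$, and this norm is at most $1+\frac{m-1}2$. Therefore
\begin{equation}\label{eq:adjacent}
\sum_{i=1}^m(I-P_{e_i})\succeq\frac{m-1}2\,I\qquad\text{on }\sV .
\end{equation}

The six pairs in $[4]$ form three perfect matchings. Order them so that their total weights satisfy $W_1\ge W_2\ge W_3$. Fix a unit vector $f\in\sV$, and let $\varepsilon_i$ be the smaller of the two values $\|(I-P_e)f\|^2$ over the $i$-th matching. Pairs from different matchings intersect, so \eqref{eq:adjacent} gives $\varepsilon_1+\varepsilon_2\ge\frac12$ and $\varepsilon_1+\varepsilon_2+\varepsilon_3\ge1$. Consequently,
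\begin{align*}
\sum_{i=1}^3W_i\varepsilon_i&=(W_1-W_2)\varepsilon_1+(W_2-W_3)(\varepsilon_1+\varepsilon_2)+W_3(\varepsilon_1+\varepsilon_2+\varepsilon_3)\\
&\ge\tfrac12(W_2+W_3),
\end{align*}
and hence
\[
\scal{f}{H_\pi f}\ge\tfrac12(W_2+W_3)+\sum_{|B|\ge3}w_B .
\]
Finally, test the random walk on the function equal to $1$ on one pair of the first matching and to $-1$ on the other. This shows that the right-hand side is at least $\gap_{\RW}(w)$, and completes the proof. \qed

\end{document}
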